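\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Av}{Av}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
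\renewcommand{\bar}{\overline}
\renewcommand{\thepart}{\Roman{part}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Positivity without homogeneity]{Canonical sheaves and equivariant positivity without homogeneity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that positivity in equivariant K-theory does not require homogeneity. If a connected solvable group acts on a complex variety, and its unipotent radical has finitely many orbits, then the canonical sheaf of every subvariety degenerates to a direct sum of canonical sheaves of orbit closures, and the equivariant expansion is positive in Graham's sense. The singularities may be arbitrary.

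This follows from a K-theoretic version of the theorems of Hirschowitz and Graham, which needs no hypothesis on the orbits. The same result gives a positivity theorem for every spherical variety.
\end{abstract}

\maketitle

\section*{Introduction}

There are two reasons why the class of a subvariety of $G/P$ is a nonnegative sum of Schubert classes. One is Kleiman transversality. The other is degeneration: when a connected solvable group $B$ acts on a projective variety, every effective cycle is rationally equivalent to an effective $B$-invariant one \cite{hirschowitz,fmss}. The second reason applies much more widely. Kumar and Nori used it for Kac--Moody flag varieties \cite{kn}, and Graham proved his equivariant positivity theorem in this way, for any variety on which the unipotent radical of $B$ has finitely many orbits \cite{graham}.

In K-theory, the known sign rules rest on the first reason. The theorems of Brion \cite{brion} and Anderson--Griffeth--Miller \cite{agm}, their Kac--Moody versions \cite{kumar,bk}, and Anderson's refinement \cite{anderson} all move an opposite Schubert variety into general position and then apply a vanishing theorem. They are therefore theorems about flag varieties, as are the recent results in quantum K-theory \cite{qk1,qk2}. The obstacle to degeneration is that a flat limit of $\O_Y$ can have nilpotents and embedded components, which contribute with uncontrolled signs.

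The purpose of this article is to remove that obstacle. We replace $\O_Y$ by the {\it canonical sheaf} $\K_Y=\rho_*\omega_Z$, where $\rho\colon Z\to Y$ is a desingularization, and we let Hodge theory choose the limit.

Throughout, $B=T\ltimes U$ is a connected solvable group over $\C$, with maximal torus $T$. It acts on a possibly reducible variety $X$, which we assume is closed and invariant in a smooth quasi-projective $B$-variety. (This is automatic if $X$ is normal and quasi-projective.) Subvarieties are closed and irreducible. A coherent sheaf $\cF$ {\it degenerates to} $\cG$ if one can pass from $\cF$ to $\cG$ in finitely many steps, each given by a flat family on $X\times\A^1$ whose fiber over $0$ is the new sheaf and whose other fibers are $B$-translates of the old one. For a subtorus $S\subset T$, we write $G^S(X)$ for the Grothendieck group of equivariant coherent sheaves.

\begin{thmA}
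Suppose $U$ has finitely many orbits on $X$, with closures $X_w$. Let $Y\subset X$ be any subvariety.
\begin{enumerate}[(i)]
\item The sheaf $\K_Y$ degenerates to a direct sum of copies of the sheaves $\K_{X_w}$.
\item Suppose $Y$ is invariant for a subtorus $S\subset T$, and for a closed subgroup $A\subset U$ normalized by $S$. Let $\beta_1,\ldots,\beta_k$ be the weights of $S$ on $\Lie U/\Lie A$, and write
\[
 [\K_Y]=\sum_w c_w\,[\K_{X_w}]\quad\text{in } G^S(X).
\]
Then each $c_w$ is a sum of terms
\begin{equation}\label{e.term}
 \ee^{\gamma}\prod_{i\in I}(\ee^{\beta_i}-1),\qquad \gamma=\sum_{i\notin I}a_i\beta_i,\quad a_i\in[0,1)\cap\Q,
\end{equation}
where $I\subset\{1,\ldots,k\}$ and $\gamma$ is a character of $S$. In particular,
\[
 c_w\in\Z_{\geq0}[\ee^{\alpha_1}-1,\ldots,\ee^{\alpha_r}-1]
\]
for every basis $\alpha_1,\ldots,\alpha_r$ of the character lattice in which the $\beta_i$ have nonnegative coordinates.
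\end{enumerate}
\end{thmA}

When $Y$ and the $X_w$ have rational singularities, Grothendieck duality converts (ii) into the familiar statement: the coefficient of $[\O_{X_w}]$ in $[\O_Y]$, multiplied by $(-1)^{\dim Y-\dim X_w}$, lies in $\Z_{\geq0}[\ee^{-\alpha_1}-1,\ldots,\ee^{-\alpha_r}-1]$. Part (i) lifts the sign rule from classes to sheaves, so it also bounds individual cohomology groups. If $X$ is projective and $E$ is a $B$-equivariant vector bundle, semicontinuity gives
\[
 h^i(\K_Y\otimes E)\leq\sum_w c_w\, h^i(\K_{X_w}\otimes E)
\]
for all $i$, where now the $c_w$ are the non-equivariant coefficients.

There is a companion result for the ideal-sheaf basis. Given a proper closed subset $\partial Y\subset Y$, let $\K_Y(\partial)=\rho_*\omega_Z(D)$, where $\rho$ is a log resolution and $D$ is the reduced preimage of $\partial Y$. We take $\partial X_w$ to be the complement of the dense orbit.

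\begin{thmB}
Suppose $X$ is closed in $\P(W)$ for a representation $W$ of $B$, and $U$ has finitely many orbits on $X$. Let $Y\subset X$ be a subvariety, and let $\partial Y$ be the support of an effective ample divisor on $Y$.
\begin{enumerate}[(i)]
\item The sheaf $\K_Y(\partial)$ degenerates to a direct sum of copies of the sheaves $\K_{X_w}(\partial)$.
\item Suppose $Y$ and $\partial Y$ are $S$-invariant, and let $\alpha_1,\ldots,\alpha_r$ be a basis of characters of $S$ in which all weights of $\Lie U$ have nonnegative coordinates. Then
\[
 [\K_Y(\partial)]=\sum_w d_w\,[\K_{X_w}(\partial)],\qquad d_w\in\Z_{\geq0}[\ee^{\alpha_1}-1,\ldots,\ee^{\alpha_r}-1].
\]
\end{enumerate}
\end{thmB}

Next we assume only that $B$ has finitely many orbits, as happens for spherical varieties. For an orbit $O$, let $M(O)$ be the lattice of weights of $B$-eigenfunctions $f_\xi$ on $O$. On an equivariant log resolution $\rho\colon Z\to\bar O$ of the boundary, the map $\xi\mapsto\Div f_\xi$ extends linearly to $M(O)_\Q$. We set
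\[
 \K_{O,\xi}=\rho_*\,\omega_Z\big(\lceil\Div f_\xi\rceil\big)\qquad\text{for }\xi\in M(O)_\Q.
\]
Up to isomorphism, this sheaf depends only on $\xi$ modulo $M(O)$. The round-up takes finitely many values on a bounded set, so there are only finitely many such sheaves.

\begin{thmC}
Suppose $B$ has finitely many orbits on $X$. For every subvariety $Y$, the sheaf $\K_Y$ degenerates to a direct sum of sheaves $\K_{O,\xi}$. If $Y$ is invariant for $S$ and $A$ as in Theorem~A, then $[\K_Y]\in G^S(X)$ is a sum of terms
\[
 \ee^{\gamma+\xi|_S}\prod_{i\in I}(\ee^{\beta_i}-1)\cdot[\K_{O,\xi}],
\]
where $\gamma$ is a rational character as in \eqref{e.term} and $\gamma+\xi|_S$ is integral.
\end{thmC}

This is a K-theoretic counterpart of the description of effective cycles on a spherical variety by Fulton, MacPherson, Sottile, and Sturmfels \cite{fmss}. All three theorems come from Theorem~\ref{t.main}, which makes no assumption on the orbits.

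The method also shows that inequalities obtained by breaking a variety into components persist in K-theory, whatever the scheme structure of the limit.

\begin{cor*}
With $X$ as in Theorem~A, let $\cY\subset X\times\A^1$ be a subvariety which dominates $\A^1$ and is invariant for the action of $S$ on the first factor. Suppose the general fiber $Y$ is irreducible, and let $Y_1,\ldots,Y_l$ be the components of the fiber over $0$. Then $c_w(Y)-\sum_i c_w(Y_i)$ is a sum of terms \eqref{e.term}, with $A$ trivial.
\end{cor*}

For $G/P$, our results overlap with those of \cite{anderson} but do not contain them. The $S$-factorizations used there allow groups $A\not\subset U$, which we do not treat. For $A\subset U$, Theorem~A needs no factorization; the cohomological form of this fact is noted in {\it loc.\ cit.} Also, $\K_Y(\partial)$ is dual to $\O_Y(-\partial Y)$ only under a hypothesis on singularities, for instance that $Y$ has rational singularities and $\partial Y$ is Du Bois.

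Several ideas below are borrowed. The induction over one-parameter subgroups is that of Hirschowitz and Graham. The view of canonical sheaves as pieces of Hodge modules is due to Koll\'ar and Saito \cite{kollar,saito3}. Specialization of the associated K-classes was studied by Sch\"urmann \cite{schurmann}; see also \cite{ramkumar} for Hodge theory and Gr\"obner degenerations. Emerton, Nadler, and Vilonen used nearby cycles to produce equivariant perverse sheaves \cite{env}. The small twist in \S\ref{s.boundary} is a device of Beilinson and Bernstein \cite{bb}, and the group action on the mixing space comes from \cite{agm}. The main new ingredient is the formula of Proposition~\ref{p.add}.

\part{Limits of Hodge modules and positivity}

\section{Background}

\subsection{Canonical sheaves}\label{ss.can}

The sheaves $\K_Y$ and $\K_Y(\partial)$ do not depend on the resolution. The sections of $\K_Y$ are the rational top forms on $Y$ which are locally square-integrable. We will use the following elementary criterion. If $Z$ is smooth, $\eta$ is a rational top form, and $h$ is a rational function whose divisor has simple normal crossings support, then $\eta\cdot h^{1/N}$ is locally square-integrable if and only if
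\begin{equation}\label{e.L2}
 \Div\eta+\big\lceil\tfrac1N\Div h\big\rceil\geq0.
\end{equation}

\subsection{Equivariant K-theory}\label{ss.K}

Let $M$ be the character lattice of $S$. We write $\ee^\gamma\in\Z[M]$ for the class of the representation of weight $\gamma$. Given an isogeny of tori $\tilde S\to S$, every $\tilde S$-equivariant sheaf on $X$ splits according to the characters of the kernel. Hence $G^{\tilde S}(X)=G^S(X)\otimes_{\Z[M]}\Z[\tilde M]$. We compute in the union of these groups,
\[
 G^S(X)\otimes_{\Z[M]}\Z[M_\Q].
\]
It retracts onto $G^S(X)$ by the $\Z[M]$-linear map which discards $\ee^\gamma$ for $\gamma\notin M$.

If $U$ has finitely many orbits, each of them is $S$-stable and isomorphic to a representation of $S$. The classes $[\K_{X_w}]$ then form a $\Z[M]$-basis of $G^S(X)$, and so do the classes $[\K_{X_w}(\partial)]$ \cite[\S5.5]{cg}.

\subsection{Hodge modules}

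We use Saito's algebraic mixed Hodge modules on smooth varieties \cite{saito1,saito2}, with underlying filtered right $D$-modules $(\M,F_\bullet)$. Call $\M$ {\it effective} if $F_{-1}\M=0$. For $Z$ smooth of dimension $d$, the module $\mathbf 1_Z=\Q^H_Z(d)[d]$ is effective, with $F_0\mathbf 1_Z=\omega_Z$. For $f$ smooth of relative dimension $d$, put $f^\dagger=f^*(d)[d]$. We need the following facts about an effective module $\M$.

\begin{enumerate}[(H1),itemsep=3pt]
\item Subquotients of $\M$ are effective, and $F_0$ is an exact functor. If $\M$ is supported on a closed subset $X$, then $F_0\M$ is a coherent $\O_X$-module \cite[3.2.6]{saito1}.

\item For $f$ smooth, $f^\dagger\M$ is effective and $F_0f^\dagger\M=f^*F_0\M\otimes\omega_f$.

\item For $f$ projective, $\cH^if_*\M$ is effective and $F_0\cH^if_*\M=R^if_*F_0\M$. This is the strictness theorem \cite[2.14]{saito2}.

\item Let $j$ be the inclusion of the complement of a smooth divisor $\{\sigma=0\}$, and let $\M$ be a direct sum of pure modules on this complement. Then $j_*\M$ and the minimal extension $j_{!*}\M$ are effective, with
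\[
 F_0\,j_*\M=V_0\cap j_*F_0\M\quad\text{and}\quad F_0\,j_{!*}\M=V_{<0}\cap j_*F_0\M.
\]
Here $V_\bullet$ is the Kashiwara--Malgrange filtration on $j_*\M$. It satisfies $V_a\cdot\sigma=V_{a-1}$, and it jumps only at integers when the monodromy of the nearby cycles is unipotent. See \cite[3.2.2--3.2.3]{saito1} and \cite[2.8]{saito2}.
\end{enumerate}

Pure modules are semisimple. A pure module with strict support $Y$ is the minimal extension of a variation of Hodge structure on an open subset of $Y$. For a resolution $\rho\colon Z\to Y$, let $\IC_Y$ be the summand of $\cH^0\rho_*\mathbf 1_Z$ with strict support $Y$. Since $\rho_*\omega_Z$ is torsion-free, (H3) gives $F_0\IC_Y=\K_Y$.

\subsection{Equivariance}\label{ss.eq}

Let a linear algebraic group $H$ act on a smooth variety $\fX$, with action and projection maps $a,p\colon H\times\fX\to\fX$. An equivariant structure on $\M$ is an isomorphism $a^\dagger\M\cong p^\dagger\M$ satisfying the cocycle condition. It makes $F_0\M$ an equivariant sheaf. The functors and identifications above are compatible with smooth base change, so they respect equivariant structures.

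When $H$ is connected, $p^\dagger$ is fully faithful (cf.\ \cite[4.2.5]{bbd}). Any isomorphism $a^\dagger\M\cong p^\dagger\M$ can then be normalized along $\{1\}\times\fX$ to give an equivariant structure, this structure is unique, and all morphisms respect it. So for connected groups, equivariance is a property. If $H$ is a product of connected subgroups as a variety, the property may be checked for each of them.

We often use one more observation. If $\M$ is equivariant, $\varphi\colon V\to\fX$ and $h\colon V\to H$ are morphisms, then the pullbacks of $\M$ by $\varphi$ and by $h\cdot\varphi$ are isomorphic.

\begin{definition}
Let $X\subset\fX$ be closed and invariant for a connected group $H$. An {\it $H$-Hodge sheaf} on $X$ is an equivariant sheaf of the form $e\cdot F_0\M$. Here $\M$ is an effective, $H$-equivariant direct sum of pure Hodge modules supported on $X$, and $e$ is an idempotent in $\End(\M)\otimes_\Q\C$.
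\end{definition}

For example, $\K_Y$ is an $H$-Hodge sheaf whenever $Y$ is $H$-invariant. The idempotents allow us to take eigenspaces of finite groups.

\section{One-parameter limits}\label{s.limits}

Let $j\colon\fX\times\Gm\to\fX\times\A^1$ be the inclusion, and let $\sigma$ be the coordinate on $\A^1$. Let $\N$ be an effective direct sum of pure modules supported on $X\times\Gm$. We define
\[
 \Psi\N=j_*\N/j_{!*}\N,
\]
regarded as a mixed Hodge module on $\fX$. It is effective and supported on $X$. Say $\N$ is {\it unipotent} if its nearby cycles at $\sigma=0$ have unipotent monodromy. The monodromy is always quasi-unipotent, so $\N$ becomes unipotent after pullback by $\sigma\mapsto\sigma^m$ for some $m$.

\begin{lemma}\label{l.limit}
If $\N$ is unipotent, then $F_0\,j_{!*}\N=(F_0\,j_*\N)\cdot\sigma$. In particular, $F_0\,j_*\N$ is an extension of $F_0\N$ with no $\sigma$-torsion, and its fiber over $0$ is $F_0\Psi\N$.
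\end{lemma}

\begin{proof}
We have $V_{<0}=V_{-1}=V_0\cdot\sigma$, and $\sigma$ acts invertibly on $j_*F_0\N$. Now apply (H4) and (H1).
\end{proof}

The weight filtration induces a filtration of $F_0\Psi\N$ whose associated graded sheaf is $F_0\gr^W\Psi\N$. The two sheaves have the same class, and the Rees construction degenerates the first to the second.

The next proposition enlarges the symmetry group of a Hodge sheaf by one unipotent direction, and records the change in its class.

\begin{proposition}\label{p.add}
Let $U'\subset U''$ be subgroups of $U$ normalized by $S$. Assume $U'$ is normal in $U''$, with $U''/U'\cong\Ga$ of weight $\beta$. Let $\cF$ be an $(S\ltimes U')$-Hodge sheaf. There are an integer $m\geq1$, an isogeny $\tilde S\to S$, and $(\tilde S\ltimes U'')$-Hodge sheaves $\cF_0,\ldots,\cF_{m-1},\cF'$ such that
\begin{equation}\label{e.step}
 [\cF]=\sum_{i=0}^{m-1}\ee^{i\beta/m}\,[\cF_i]+(\ee^\beta-1)\,[\cF'],
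\end{equation}
and $\cF$ degenerates to the Hodge sheaf $\cF_0\oplus\cdots\oplus\cF_{m-1}$. If $\beta=0$, one may take $\tilde S=S$, and the degeneration is $S$-equivariant.
\end{proposition}

\begin{proof}
Write $\cF=e\cdot F_0\M$. Once $m$ is fixed, all the modules and exact sequences below are additive functors of $\M$. The idempotent $e$ acts on each of them, so we may omit it from the notation.

Exponentiating a weight vector in $\Lie U''\smallsetminus\Lie U'$ gives a homomorphism $u\colon\Ga\to U''$ with $s\,u(t)s^{-1}=u(\beta(s)t)$. Let $\tau$ be an affine coordinate on $\P^1$, and put $\sigma=1/\tau$. Consider the smooth morphism
\[
 \varphi_m\colon\fX\times\A^1_\tau\to\fX,\qquad(x,\tau)\mapsto u(-\tau^m)\cdot x,
\]
and let $\N_m=\varphi_m^\dagger\M$. Choose $m$ so that $\N=\N_m$ is unipotent at $\sigma=0$. Choose $\tilde S$ so that $\beta/m$ is a character.

Let $\tilde S\times\mu_m$ act on $\A^1_\tau$ by the character $q=\ee^{\beta/m}\zeta$, where $\zeta$ is the tautological character of $\mu_m$. Let $\mu_m$ act trivially on $\fX$. Then $\varphi_m$ is equivariant, and hence so is $\N$. Since $u(t)$ normalizes $U'$, the module $\N$ is also equivariant for $U'$ acting on the first factor. Write $j\colon\fX\times\A^1_\tau\to\fX\times\P^1$ for the inclusion and $\pi\colon\fX\times\P^1\to\fX$ for the projection.

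\medskip\noindent
{\it Step 1: $\Psi\N$ is $(\tilde S\ltimes U'')$-equivariant.} It inherits equivariance for $\tilde S$ and $U'$, so only $u(\Ga)$ needs attention. The translation $t\mapsto t+c$ does not lift to the cover $t=\tau^m$, but it lifts \'etale locally near $\sigma=0$. Let
\[
 Q=\{(c,\sigma,r)\in\A^2\times\Gm \mid r^m=1+c\sigma^m\}.
\]
Both $(c,\sigma)$ and $(c,\sigma/r)$ define \'etale maps $Q\to\A^2$; for the second, note that $r^{-m}=1-c(\sigma/r)^m$. So the two morphisms $\fX\times Q\to\fX\times\A^1_\sigma$ given by
\[
 (x,c,\sigma,r)\mapsto(x,\sigma)\qquad\text{and}\qquad(x,c,\sigma,r)\mapsto(u(c)x,\ \sigma/r)
\]
are smooth. They pull back $\{\sigma=0\}$ to the same divisor. Away from that divisor their compositions with $\varphi_m$ agree, because $(r/\sigma)^m=\sigma^{-m}+c$. Thus the two pullbacks of $\N$ agree. By smooth base change, so do the two pullbacks of $j_*\N/j_{!*}\N$.

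Now restrict to the connected component $\{\sigma=0,\ r=1\}\cong\fX\times\Ga$ of the divisor. There the two morphisms are the projection and the action of $u(\Ga)$. This proves the claim.

\medskip\noindent
{\it Step 2: the direct image.} The morphism $\pi\circ j$ is affine, so $\cH^i\pi_*j_*\N=0$ for $i>0$ by Artin vanishing \cite[4.1.1]{bbd}. By (H3),
\begin{equation}\label{e.artin}
 R\pi_*F_0\,j_*\N=F_0\,\cH^0\pi_*j_*\N.
\end{equation}
Let $\Av\M$ be the $\mu_m$-invariant part of $\cH^0\pi_*j_*\N$. The invariant part of the direct image of $\N$ under $\tau\mapsto\tau^m$ is $\N_1$, so
\[
 \Av\M=\cH^0(\mathrm{pr}_{\fX})_*\N_1.
\]
Put $H'=S\ltimes U'$ and $H''=S\ltimes U''$. Identify $\A^1$ with $H''/H'$ by means of $u$, and let $H''$ act diagonally on $\fX\times\A^1$. Then
\[
 \varphi_1(h\cdot(x,t))=\big(u(-h\cdot t)\,h\,u(t)\big)\cdot\varphi_1(x,t),
\]
and the factor in parentheses lies in $H'$. Hence $\N_1$ is $H''$-equivariant, and so is $\Av\M$.

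\medskip\noindent
{\it Step 3: the formula.} Let $\cG=F_0\,j_{!*}\N$. By Lemma~\ref{l.limit}, $F_0\,j_*\N=\cG(\infty)$. By (H2), the fiber of $\cG$ over $\tau\in\A^1$ is a translate of $\cF$, and the fiber over $\tau=0$ is equivariantly $\cF\otimes\C\,d\tau$. The sections $1$ and $\tau$ of $\O(\infty)$ give equivariant exact sequences
\begin{gather*}
 0\to\cG\to\cG(\infty)\to F_0\Psi\N\to0,\\
 0\to\cG\otimes\C\tau\to\cG(\infty)\to\cF\otimes\C\,d\tau\to0.
\end{gather*}
The lines $\C\tau$ and $\C\,d\tau$ both have class $q^{-1}$. Set $a=[R\pi_*\cG(\infty)]$ and $b=[R\pi_*\cG]$ in $G^{\tilde S\times\mu_m}(X)$. The two sequences say that $[F_0\Psi\N]=a-b$ and $[\cF]=qa-b$. Therefore
\[
 [\cF]=[F_0\Psi\N]+(q-1)\,a.
\]
Multiply by $1+q+\cdots+q^{m-1}$ and take $\mu_m$-invariants. Since $\mu_m$ acts trivially on $\cF$, the left side remains $[\cF]$. Using $q^m=\ee^\beta$ and \eqref{e.artin}, we get
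\[
 [\cF]=\sum_{i=0}^{m-1}\ee^{i\beta/m}\big[(\zeta^i\otimes F_0\Psi\N)^{\mu_m}\big]+(\ee^\beta-1)\,[F_0\Av\M].
\]
Let $\cF_i$ be the $\zeta^{-i}$-eigensheaf of $F_0\gr^W\Psi\N$, and let $\cF'=F_0\gr^W\Av\M$. By Steps 1 and 2, these are Hodge sheaves for $\tilde S\ltimes U''$. This proves \eqref{e.step}.

Finally, $\cG(\infty)$ is flat over $\A^1_\sigma$, and it degenerates $\cF$ to $F_0\Psi\N$. That sheaf degenerates to $F_0\gr^W\Psi\N=\bigoplus\cF_i$. When $\beta=0$, the torus $S$ acts trivially on $\P^1$ and commutes with $u(t)$, so both degenerations are equivariant.
\end{proof}

A torus direction is easier, and does not change the class.

\begin{proposition}\label{p.mult}
Let $\cF$ be an $(S\ltimes U)$-Hodge sheaf, and let $\lambda\colon\Gm\to T$ be a cocharacter. For some $m\geq1$, with $\Gm$ acting through $\lambda^m$, the sheaf $\cF$ degenerates to a Hodge sheaf for $(S\times\Gm)\ltimes U$ which has the same class in $G^S(X)$.
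\end{proposition}

\begin{proof}
Write $\cF=e\cdot F_0\M$. Let $\N=\varphi^\dagger\M$, where $\varphi\colon\fX\times\Gm\to\fX$ is given by $\varphi(x,\sigma)=\lambda(\sigma^{-m})x$, and $m$ is chosen to make $\N$ unipotent. This module is equivariant for $S\ltimes U$ acting on the first factor, and for $\Gm$ acting by $c\cdot(x,\sigma)=(\lambda(c^m)x,c\sigma)$. Both actions extend over $\sigma=0$, so $\Psi\N$ is equivariant for both.

By Lemma~\ref{l.limit}, $e\cdot F_0\,j_*\N$ is an $S$-equivariant flat family over $\A^1$, with fibers $\cF$ over $1$ and $e\cdot F_0\Psi\N$ over $0$. These have the same class, by homotopy invariance. So $e\cdot F_0\gr^W\Psi\N$ has the required properties.
\end{proof}

\section{The positivity theorem}

Here $X$ is any $B$-variety satisfying our standing assumption.

\begin{theorem}\label{t.main}
Let $S\subset T$ be a subtorus, let $A\subset U$ be a closed subgroup normalized by $S$, and let $\beta_1,\ldots,\beta_k$ be the weights of $S$ on $\Lie U/\Lie A$. Let $\cF$ be an $(S\ltimes A)$-Hodge sheaf on $X$. There is an isogeny $\tilde T\to T$ for which the following hold, with $\tilde B=\tilde T\ltimes U$.
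\begin{enumerate}[(1)]
\item The sheaf $\cF$ degenerates to a $\tilde B$-Hodge sheaf.
\item In $G^S(X)\otimes_{\Z[M]}\Z[M_\Q]$, the class $[\cF]$ is a finite sum of terms
\[
 \ee^{\sum_{i\notin I}a_i\beta_i}\prod_{i\in I}(\ee^{\beta_i}-1)\cdot[\cH],
\]
where $I\subset\{1,\ldots,k\}$, $a_i\in[0,1)\cap\Q$, and $\cH$ is a $\tilde B$-Hodge sheaf.
\end{enumerate}
\end{theorem}

\begin{proof}
A proper subalgebra of a nilpotent Lie algebra is properly contained in its normalizer. Adjoining one weight vector at a time, we obtain a chain
\[
 A=U_0\subset U_1\subset\cdots\subset U_k=U
\]
of $S$-stable subgroups, each normal in the next. After renumbering, $U_i/U_{i-1}$ is one-dimensional of weight $\beta_i$.

Apply Proposition~\ref{p.add} along this chain, replacing $S$ by a finite cover when necessary. At the $i$th stage, each term is replaced by a sum of terms, each of which acquires one factor: either $\ee^{\beta_i}-1$, or $\ee^{a\beta_i}$ with $0\leq a<1$. At the end we have Hodge sheaves for $\tilde S\ltimes U$.

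Now apply Proposition~\ref{p.mult} to each of these sheaves, running through a basis of cocharacters of a torus complementary to $S$. This proves (2). Composing the degenerations in the two propositions proves (1).
\end{proof}

\part{Varieties with finitely many orbits}

To make Theorem~\ref{t.main} explicit, we need to know the equivariant Hodge sheaves. When there are finitely many orbits, we can list them.

\section{Equivariant Hodge sheaves}

\begin{lemma}\label{l.classify}
Let $H$ be a connected solvable group with finitely many orbits on $X$. Every $H$-Hodge sheaf is equivariantly isomorphic to a direct sum of sheaves
\[
 f_\xi\cdot\K_{O,\xi}\cong\ee^\xi\otimes\K_{O,\xi}.
\]
Here $O=H/K$ is an orbit, and $f_\xi$ is an eigenfunction of weight $\xi$ on the cover $H/K^\circ$. If the unipotent radical of $H$ is transitive on $O$, this sheaf is $\K_{\bar O}$, with its natural equivariant structure.
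\end{lemma}

\begin{proof}
Consider $e\cdot F_0\M$. The decomposition of $\M$ by weight and strict support is canonical, so it is compatible with $e$ and with the equivariant structure. We may therefore assume $\M$ is pure, with strict support the closure of an orbit $O=H/K$.

By equivariance, $\M$ is given on $O$ by a variation of Hodge structure whose pullback to $H$ is constant, say with fiber $V$. The stabilizer acts on the rational Hodge structure $V$ through the finite group $\Pi=K/K^\circ$. Let $\nu\colon Y'\to\bar O$ be the normalization of $\bar O$ in $H/K^\circ$. As $\nu$ is finite, $\nu_*\IC_{Y'}$ has strict support $\bar O$. With the appropriate Tate twist of $V$, it follows that
\[
 \M\cong(\nu_*\IC_{Y'}\otimes V)^\Pi.
\]
By uniqueness of equivariant structures, this isomorphism is equivariant for the trivial action of $H$ on $V$. Effectivity says $F_{-1}V=0$, and $e$ acts through $V_\C$, commuting with $\Pi$. Hence
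\[
 e\cdot F_0\M\cong(\nu_*\K_{Y'}\otimes eF_0V)^\Pi.
\]

The group $K$ is an extension of a subgroup of the torus $H/R_u(H)$ by a connected unipotent group. So $\Pi$ is abelian, and each of its characters extends to $H$. Thus $e\cdot F_0\M$ is a direct sum of $\Pi$-eigensheaves of $\nu_*\K_{Y'}$. Each eigensheaf consists of the locally square-integrable forms $f_\xi\,\eta$, for one eigenfunction $f_\xi$, where $\eta$ runs over rational top forms on $O$. By \eqref{e.L2}, this eigensheaf is $f_\xi\cdot\K_{O,\xi}$.

If $R_u(H)$ is transitive on $O$, then $K$ surjects onto $H/R_u(H)$. So $K$ is connected, and $\nu_*\K_{Y'}=\K_{\bar O}$.
\end{proof}

\begin{proof}[Proof of Theorems~A and C]
Apply Theorem~\ref{t.main} to $\cF=\K_Y$, and decompose the resulting $\tilde B$-Hodge sheaves by Lemma~\ref{l.classify}. In the situation of Theorem~A, the $B$-orbits are $U$-orbits, so only the sheaves $\K_{X_w}$ occur. This gives the degenerations. It also gives the expansions, except that some exponents may fail to be integral. Applying the retraction of \S\ref{ss.K} discards those terms and leaves $[\K_Y]$ unchanged.

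For the last assertion of Theorem~A, the characters $\gamma$ and $\beta_i$ all have nonnegative integer coordinates in the basis $\alpha_1,\ldots,\alpha_r$. For any such character $\delta$, the element $\ee^\delta-1$ lies in $\Z_{\geq0}[\ee^{\alpha_1}-1,\ldots,\ee^{\alpha_r}-1]$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $\N$ be the restriction of $\IC_\cY$ to $\{\sigma\neq0\}$. A base change $\sigma\mapsto\sigma^m$ changes neither the general fibers nor the $Y_i$, so we may assume $\N$ is unipotent. The general fiber of $F_0\N$ is $\K_Y$. By Lemma~\ref{l.limit} and homotopy invariance,
\[
 [\K_Y]=[F_0\gr^W\Psi\N]\quad\text{in }G^S(X).
\]
Let $\nu\colon\cY'\to\cY$ be the normalization, with reduced special fiber $D$. Over the generic point of $Y_i$, both $\cY'$ and $D$ are smooth, and $D\to Y_i$ is finite and \'etale. There the residue sequence identifies $\Psi\N$ with $\nu_*\mathbf 1_D$, which has $\mathbf 1_{Y_i}$ as a summand. By semisimplicity,
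\[
 \gr^W\Psi\N\cong\IC_{Y_1}\oplus\cdots\oplus\IC_{Y_l}\oplus\M'.
\]
So $[\K_Y]-\sum[\K_{Y_i}]$ is the class of the $S$-Hodge sheaf $F_0\M'$, and the preceding proof applies to it.
\end{proof}

\section{Boundary divisors}\label{s.boundary}

In this section $X\subset\P(W)$ is projective, with finitely many $U$-orbits. We first prove a more general form of Theorem~B(i). The idea is to twist by a small fraction of $\O(1)$, which can be done on the cone over $X$.

\begin{theorem}\label{t.ample}
Let $f\colon Z\to X$ be a morphism from a smooth projective variety, and let $L$ be a line bundle on $Z$. Suppose $L-\Delta$ is ample, for a $\Q$-divisor $\Delta$ with simple normal crossings support and coefficients in $[0,1)$. Then $f_*(\omega_Z\otimes L)$ degenerates to a direct sum of copies of the sheaves $\K_{X_w}(\partial)$.
\end{theorem}

\begin{proof}
Since $U$ is unipotent, $\O_{X_w}(1)$ has a nonzero invariant section $s_w$. It has no zeros on the dense orbit. For $k\gg0$, there is also a nonzero invariant section of $\O_{X_w}(k)$ vanishing on $\partial X_w$, and this must be a multiple of $s_w^k$. So the zero set of $s_w$ is exactly $\partial X_w$. Fix a log resolution of each pair $(X_w,\partial X_w)$.

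Choose $N\geq2$ larger than all the multiplicities of the $s_w$ on these resolutions. Take it also so large and divisible that $N\Delta$ is integral and $L^N(-N\Delta)\otimes f^*\O(-1)$ is very ample. By Bertini's theorem, there is a section $\theta$ of $L^N\otimes f^*\O(-1)$ such that $\frac1N\Div\theta$ has simple normal crossings support and coefficients in $[0,1)$.

Let $p\colon\hat X\to X$ be the punctured cone in $W\smallsetminus0$, and let $c\in\Gm$ act on it by the scalar $c^N$. The group $\Gm\times U$ has finitely many orbits on $\hat X$. For a $\Gm$-equivariant sheaf $\cF$ on $\hat X$, let $\cF^{[1]}$ be the part of $p_*\cF$ of degree one, that is, the sections $s$ with $c^*s=cs$. This is an exact functor to coherent sheaves on $X$. It commutes with translation by $U$, and it takes equivariant flat families to flat families, compatibly with passage to fibers.

Consider the cyclic cover
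\[
 \{(z,v,y)\mid v\in f^*\O(-1)_z\smallsetminus0,\ y\in L_z,\ y^N=\theta(z)/v\}
\]
of $Z\times_X\hat X$, with the action $c\cdot(z,v,y)=(z,c^Nv,c^{-1}y)$. Let $Z'$ be an equivariant desingularization, with its projective morphism $g\colon Z'\to\hat X$. By (H3), $\cF=g_*\omega_{Z'}$ is a $\Gm$-Hodge sheaf.

The rational top forms of degree one on $Z'$ are the forms $y^{-1}\eta\wedge d\log v$, where $\eta$ is a rational section of $\omega_Z\otimes L$. Such a form is locally square-integrable exactly when $\eta\cdot\theta^{-1/N}$ is. By \eqref{e.L2}, this means that $\eta$ is regular. So
\[
 \cF^{[1]}=f_*(\omega_Z\otimes L).
\]

All weights of $\Gm$ on $\Lie U$ are zero. By repeated use of Proposition~\ref{p.add}, $\cF$ degenerates $\Gm$-equivariantly to a $(\Gm\times U)$-Hodge sheaf. Lemma~\ref{l.classify} describes the summands of this sheaf. Over the dense orbit of $p^{-1}X_w$, the cover $H/K^\circ$ is obtained by adjoining $s_w^{1/N}$, which has degree one. So each summand consists of the locally square-integrable forms $s_w^{i/N}\hat\eta$, for some $w$ and $0\leq i<N$, where $\hat\eta$ is a rational top form on $p^{-1}X_w$.

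The degree one part of this summand is zero unless $i=1$. For $i=1$, it is the sheaf of rational top forms $\eta$ on $X_w$ such that $\eta\cdot s_w^{1/N}$ is locally square-integrable. By our choice of $N$, the round-up of $\frac1N\Div s_w$ on the log resolution is the reduced boundary. So this sheaf is $\K_{X_w}(\partial)$. Applying $(\,\cdot\,)^{[1]}$ to the degeneration of $\cF$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $H$ be an effective ample divisor with support $\partial Y$. There are a log resolution $\rho\colon Z\to Y$ and an effective $\Q$-divisor $E$ with coefficients less than $1$, such that $\rho^*H-E$ is ample and $D\cup E$ has simple normal crossings \cite[Proposition~2.61]{km}. Put $L=\O(D)$ and $\Delta=D-\delta(\rho^*H-E)$. For small rational $\delta>0$, the coefficients of $\Delta$ lie in $[0,1)$, and $L-\Delta$ is ample. So (i) follows from Theorem~\ref{t.ample}.

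Since (i) does not require homogeneity, we can deduce (ii) by applying it to a mixing space. For $m\geq2$, let $\E=(\C^m\smallsetminus0)^r$, with $S$ acting on the $i$th factor by $\alpha_i$. Form the quotient by the diagonal action,
\[
 \cX=(\E\times X)/S\ \to\ \P=(\P^{m-1})^r.
\]
An equivariant sheaf $\cF$ on $X$ determines a sheaf $\cF_\P$ on $\cX$. Multiplication by $z_i=\ee^{\alpha_i}-1$ corresponds to multiplication by $[\O_i(1)]-1$.

Let $\Gamma$ be the unipotent group of $S$-equivariant morphisms $\E\to U$. The exponential map identifies it with the space of sections of the bundle on $\P$ associated to $\Lie U$. This bundle is globally generated, by our hypothesis on the basis, so every evaluation map $\Gamma\to U$ is surjective. Let $U_m\subset GL_m$ be the unitriangular group. The unipotent group $\Gamma\rtimes U_m^r$ then acts on $\cX$ with finitely many orbits. Their closures are the mixing spaces of the $X_w$, restricted to products of coordinate subspaces $\P^J\subset\P$ of codimensions $J=(j_1,\ldots,j_r)$. This group also acts on the mixing space of $\P(W)$, which is smooth and projective, so $\cX$ has an equivariant projective embedding.

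Let $\cY$ be the mixing space of $Y$. As its boundary, take the mixing space of $\partial Y$ together with the preimage of $\partial\P$, a union of one hyperplane from each factor. On the normalization of $\cY$, this boundary is the support of an effective ample divisor, which is all that the proof of (i) used. Computing on equivariant log resolutions, we find
\[
 \K_\cY(\partial)=\K_Y(\partial)_\P\otimes\omega_\P(\partial\P),
\]
and similarly for the orbit closures. By adjunction, $[\omega_{\P^J}(\partial\P^J)]=z^J\,[\omega_\P(\partial\P)]$. Applying (i) and cancelling the line bundle $\omega_\P(\partial\P)$, we obtain
\[
 [\K_Y(\partial)_\P]=\sum_{w,J}d_{w,J}\,z^J\,[\K_{X_w}(\partial)_\P],\qquad d_{w,J}\in\Z_{\geq0}.
\]
The classes on the right form a $\Z$-basis for the Grothendieck group of $\cX$. Hence $d_{w,J}$ is the coefficient of $z^J$ in the power series expansion of $d_w$, whenever all $j_i<m$. Since $m$ is arbitrary, this series has nonnegative coefficients.

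It remains to see that the series is finite. Setting all $z_i=z$ gives a series with nonnegative coefficients which represents a Laurent polynomial in $1+z$. By Pringsheim's theorem, its only pole cannot be at $z=-1$, so it is a polynomial. By nonnegativity, the original series is also a polynomial.
\end{proof}

\section{Examples}

\begin{example}
Let $X=\P^1$, with $U$ acting by translations of weight $\alpha$. For $Y=\{0\}$, we have $m=1$ in Proposition~\ref{p.add}, and \eqref{e.step} reads
\[
 [\O_0]=[\O_\infty]+(\ee^\alpha-1)\big([\omega_{\P^1}]+[\O_\infty]\big).
\]
\end{example}

\begin{example}
Fractional coefficients $a_i$ are necessary in \eqref{e.term}. Let $U=\Ga^2$ act on $X=\P^1\times\P^1$ by translating the coordinates $x$ and $y$. Let $S=\Gm$ act with weights $\beta_1=3$ and $\beta_2=2$, and write $q=\ee^1$. Take $Y$ to be the closure of the cusp $x^2=y^3$. Localization gives
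\begin{align*}
 [\K_Y]&=(1+q)(q^3-1)\,[\K_X]+(q^3+q^4)\,[\K_{\{x=\infty\}}]\\
 &\qquad+(q^2+q^3+q^4)\,[\K_{\{y=\infty\}}]+(q+q^2+q^3+q^4)\,[\O_{(\infty,\infty)}].
\end{align*}
The first coefficient is $(1+\ee^{\beta_2/2})(\ee^{\beta_1}-1)$, which does not lie in $\Z[\ee^{\beta_1},\ee^{\beta_2}]$.
\end{example}

\begin{example}
Let $X_v$ be a Schubert variety for a semisimple or Kac--Moody group. It has rational singularities, and $\K_{X_v}(\partial)$ is dual to $\O_{X_v}(-\partial)$. Take $X=X_v\times X_v$, with $Y$ the diagonal and $S$ the diagonal adjoint torus. The coefficients in Theorems~A and B are then dual to the structure constants of equivariant K-theory in its two Schubert bases. We recover the sign rules for these constants from \cite{agm,kumar,bk}, without any use of opposite Schubert varieties.
\end{example}

\begin{example}
Let $U\subset\C^n$ be a linear subspace, and let $X$ be its closure in $(\P^1)^n$ \cite{ab}. This variety is usually singular, and its $U$-orbits are indexed by the flats of the matroid of $U$. By Theorem~A, the canonical sheaf of any subvariety of $X$ degenerates to a direct sum of canonical sheaves indexed by flats.
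\end{example}

\begin{example}
Let $X$ be a smooth projective toric variety, with $B=T$ and character lattice $M$. The sheaves $\K_{O,\xi}$ are line bundles on orbit closures, Serre dual to the Frobenius summands described by Thomsen \cite{thomsen}. Let $L$ be ample, with polytope $P$, and let $P_O$ be the face corresponding to $O$. The sheaf $\K_{O,\xi}\otimes L$ has no higher cohomology, and its sections are indexed by the points of $\xi+M$ in the relative interior $P_O^\circ$. So Theorem~C attaches to every subvariety $Y\subset X$ a finite list of pairs $(O_i,\xi_i)$ such that
\[
 h^0(Y,\K_Y\otimes L)=\sum_i\#\big(P^\circ_{O_i}\cap(\xi_i+M)\big)
\]
for all ample $L$ simultaneously.
\end{example}

\end{document}
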